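# A complete semiorthogonal decomposition for moduli of rank three bundles on a curve

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $C$ be a smooth projective complex curve of genus $g\ge2$, with canonical bundle $K$, Jacobian $J$ and symmetric powers $C_a$ (empty for $a<0$). Put $s=g-1$. Let $M(r,\mathcal L)$ be the moduli space of stable bundles of rank $r$ and determinant $\mathcal L$, where $d=\deg\mathcal L$ is prime to $r$. We write $D(-)$ for the bounded derived category.

**Previous results.** For $d=1$ and large $g$, Belmans–Mukhopadhyay [BM] found two exceptional line bundles and two copies of $D(C)$ that are semiorthogonal in $D(M(r,\mathcal L))$, with an undetermined complement. Lee–Moon extended this to all coprime degrees when $g\ge6$ [LM1], and embedded $D(C_a)$ for large rank [LM2].

In rank two the decomposition is known completely. Tevelev–Torres [TT] and Xu–Yau [XY] constructed the components, and Tevelev [Tev] proved that they generate.

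In higher rank, the strongest result I know is due to Xu [Xu]. For $r=3$ it gives the components (A) below, again with an undetermined complement. Gómez–Lee [GL] conjectured a complete list of components in rank three. Lee–Moon [LM1, Conjecture 1.2] conjectured that products of symmetric powers and Jacobians suffice in every rank.

**Theorem.** *For every $C$ of genus $g\ge2$ and every $d$ prime to $3$, the category $D(M(3,\mathcal L))$ has a semiorthogonal decomposition with exactly the following components, where $a,b\ge0$.*

* **(A)** *For each $(a,b)$ with $a+2b\le3s$ and $2a+b\le3s$: two copies of $D(C_a\times C_b)$, except that $(s,s)$ gives one copy.*
* **(B)** *For each $(a,b)$ with $a+2b<3s<2a+b$: two copies of $D(C_{2s-a}\times C_b)$, and $2\lfloor(2y+1)/3\rfloor$ copies of $D(J\times C_b)$, where $y=3s-a-2b$.*

The new assertions are the existence of the components (B), which occur in every genus, and generation: there is no remaining complement, not even a phantom. For example, when $g=2$ the components are four exceptional objects, four copies of $D(C)$, two of $D(J)$, and one of $D(C\times C)$.

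For $d=1$ the decomposition contains the collection of [BM], up to a twist, and so determines its complement. After splitting each $D(C_a)$ with $a\ge g$ by Toda's decomposition, our list of components equals the Gómez–Lee list (§7). I do not claim that the components regroup into their coarser form, and I prove nothing for $r\ge4$.

The weight arguments follow Teleman, Teleman–Woodward and Halpern-Leistner [Tel, TW, HL]. Our kernels are modelled on Xu's global Weyl modules. Lemmas 3(a) and 4 are versions of his results, proved directly here. The use of sections with prescribed zeros is inspired by [Tev]. The main new tool is Proposition 7.

## 2. Preliminaries

All functors, including $\operatorname{Sym}$ and $\Lambda$, are derived. We suppress shifts and some tensor signs.

### 2.1. Stacks and spans

Let $\mathcal B$ be the stack of rank three bundles $E$ with an isomorphism $\det E\cong\mathcal L$. Its stable locus $\mathcal M$ is a $\mu_3$-gerbe over $M=M(3,\mathcal L)$. The category $D(M)$ is the direct summand of $D(\mathcal M)$ with trivial central character.

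Put $\mathcal D=\det R\Gamma(C,E)^{-1}$. Then $\mathcal D^3$ descends to the ample generator $\Theta$, and $\omega_{\mathcal M}=\mathcal D^{-6}$. For a line bundle $L$ on $C$, both $R\Gamma(EL)$ and $R\Gamma(E^\vee L)$ have determinant $\mathcal D^{-1}$. Put
$$e(L)=\deg(E\otimes L)=d+3\deg L.$$
The *mirror* of a construction is obtained by replacing $E$ with $E^\vee$ and $d$ with $-d$.

For a class $\mathcal S$ of objects on $\mathcal M$, or on a smooth projective variety, its *span* is $[\mathcal S]=({}^\perp\mathcal S)^\perp$. Thus $X\in[\mathcal S]$ if $R\Gamma(H\otimes X)=0$ for every $H$ such that $R\Gamma(H\otimes\mathcal S)=0$. We use the following formal facts.

* Spans are thick, and by Serre duality they commute with dualisation.
* An admissible subcategory equals its span.
* A Fourier–Mukai functor sends $[\mathcal S]$ into the span of the image of $\mathcal S$. In particular, its image lies in the span of the fibres of its kernel.

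For $\lambda=(a,b)\in\mathbb N^2$ put
$$p=p(\lambda)=a+2b,\qquad q=q(\lambda)=2a+b,\qquad c=a-s,\qquad C_\lambda=C_a\times C_b.$$
Write $\nu\le\lambda$ if $p(\nu)\le p(\lambda)$ and $q(\nu)\le q(\lambda)$. An *evaluation bundle of type $\lambda$* is a bundle
$$E_{x_1}\otimes\dots\otimes E_{x_a}\otimes E^\vee_{y_1}\otimes\dots\otimes E^\vee_{y_b}.$$
Let $\mathcal T(P,Q)\subset D(\mathcal M)$ be the span of those with $p\le P$ and $q\le Q$. Define $\mathcal T_{\le\lambda}$ and $\mathcal T_{<\lambda}$ similarly, and put $\mathcal P(n)=[\mathcal T(n,\infty),\mathcal T(\infty,n)]$.

### 2.2. Kernels

We use the same symbol for a kernel and its Fourier–Mukai functor. Let $\pi:C^a\times C^b\to C_\lambda$ be the quotient map, and put
$$\mathcal E_\lambda=E^{\boxtimes a}\boxtimes(E^\vee)^{\boxtimes b},\qquad \Sigma_\lambda=(\pi_*\mathcal E_\lambda)^{\mathfrak S_a\times\mathfrak S_b}.$$
If $L^{(a)}$ is the descent of $L^{\boxtimes a}$ to $C_a$, then $\Sigma_{(a,0)}(L^{(a)})=\operatorname{Sym}^aR\Gamma(EL)$.

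**Lemma 1.** *The cone of $\pi^*\Sigma_\lambda\to\mathcal E_\lambda$ has fibres in $\mathcal T_{<\lambda}$. Consequently, modulo $\mathcal T_{<(a,0)}$,*
$$\Lambda^aR\Gamma(EKL)\equiv\Sigma_{(a,0)}(\omega_{C_a}\otimes L^{(a)}).$$

*Proof.* On a fibre, the map comes from a map of representations of the jet group of $\mathrm{SL}_3$ at the chosen points. Both have highest weight $\lambda$ with multiplicity one, and the map is an isomorphism on that weight space. Each composition factor of its kernel or cokernel therefore gives a summand of an evaluation bundle of smaller type. For the last assertion, apply the kernels to $(KL)^{\boxtimes a}$ and take anti-invariants. ∎

We correct $\Sigma_\lambda$ by a Koszul complex. A matching of $j$ of the first $a$ coordinates with $j$ of the last $b$ coordinates defines a diagonal in $C^a\times C^b$. On it, place the tensor product of the unmatched factors of $\mathcal E_\lambda$, in degree $j$, twisted by the orientation line of the set of matched pairs. Restriction and contraction define a differential. Let $\Delta_\lambda$ be the invariant pushforward of this complex to $C_\lambda\times\mathcal B$. Its $j$-th term is
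$$\alpha_{j*}\bigl(\Sigma_{(a-j,b-j)}\boxtimes\ell_j\bigr),\qquad \alpha_j(D_1,D_2,D)=(D_1+D,D_2+D),\tag{1}$$
for a line bundle $\ell_j$ on $C_j$. Thus $\Delta_\lambda\equiv\Sigma_\lambda$ modulo $\mathcal T_{<\lambda}$, and $\mathcal T_{\le\lambda}$ is spanned by $\mathcal T_{<\lambda}$ and the image of $\Delta_\lambda$.

### 2.3. Two known results

Let $V$ be a perfect complex of amplitude $[0,1]$ and rank $\chi$, and let $\rho:\mathbb P(V)\to S$ be its derived space of lines. The generalised Serre theorem [Ji, Theorem 5.6] gives a triangle
$$\operatorname{Sym}^nV^\vee\to\rho_*\mathcal O(n)\to\operatorname{Sym}^{-n-\chi}V\otimes\det V,\tag{2}$$
where negative symmetric powers are zero.

For $e\equiv d\pmod 3$, let $\mathcal J_e\subset D(C_\lambda)$ be the span of the objects $L^{(a)}\boxtimes G$ with $e(L)=e$ and $G\in D(C_b)$. Equivalently, it is spanned by one such $L^{(a)}$ tensored with all pullbacks from $\operatorname{Pic}^a(C)\times C_b$. We have $\omega_{C_a}\otimes\mathcal J_e=\mathcal J_{e-3c}$.

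If $c>0$, then $\mathcal J_e\simeq D(J\times C_b)$, and for every integer $e_0$ there is a decomposition
$$D(C_\lambda)=\bigl\langle D(C_{2s-a}\times C_b),\ (\mathcal J_e)_{e_0\le e<e_0+3c}\bigr\rangle,\tag{3}$$
with $e$ increasing. This is Toda's decomposition of $D(C_a)$ [To, JL], base changed to $C_b$.

### 2.4. Objects with two presentations

If $e=e(L)<0$, stability makes $H^1(EL)$ a bundle of rank $3s-e$ and determinant $\mathcal D$ on $\mathcal M$. Duality of exterior powers and Serre duality give
$$\operatorname{Sym}^aR\Gamma(EL)\cong\Lambda^{3s-e-a}R\Gamma(E^\vee KL^{-1})\otimes\mathcal D.\tag{4}$$
Let $\mathcal X(P,Q)$ be spanned by the objects $\operatorname{Sym}^aR\Gamma(EL)\otimes Y$, where $e=e(L)<0$, the bundle $Y$ is an evaluation bundle of type $\nu$, and
$$a+p(\nu)\le P,\qquad 3s-e-a+q(\nu)\le Q.$$
Write $\mathcal X^*(P,Q)$ for its mirror. By (4),
$$\mathcal X(P,Q)\subset\mathcal T(P,\infty)\cap\mathcal T(\infty,Q)\mathcal D,\qquad \mathcal X(P,Q)^\vee\mathcal D=\mathcal X(Q,P).\tag{5}$$
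To a pair $(\lambda,e)$ we attach the integers
$$u=e+q,\qquad v=3s-e-a+b,\qquad\text{so that}\quad u+v=3s+p.$$

**Lemma 2.** *$\mathcal X(P,Q)$ is the span of the categories $\Delta_\lambda(\mathcal J_e)$ with $e<0$, $p\le P$ and $v\le Q$.*

*Proof.* By (1), the $j$-th term of $\Delta_\lambda(L^{(a)}\boxtimes G)$ is $\operatorname{Sym}^{a-j}R\Gamma(EL)$ tensored with an object of $\mathcal T_{\le(0,b-j)}$. This proves one inclusion.

For the other, take a generator of $\mathcal X(P,Q)$ and induct lexicographically on $(q(\nu),p(\nu))$. Suppose first that $Y=E_x\otimes Y'$. The object $\operatorname{Sym}^{a+1}R\Gamma(EL(-x))\otimes Y'$ has a filtration with quotients
$$\operatorname{Sym}^{a+1-l}R\Gamma(EL)\otimes\Lambda^lE_x\otimes Y',\qquad 0\le l\le3.$$
Our generator is the quotient $l=1$. Since $\Lambda^2E_x=E_x^\vee$ and $\Lambda^3E_x=\mathcal O$, the whole object and the other quotients are generators of $\mathcal X(P,Q)$ with smaller $q(\nu)$.

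Otherwise $\nu=(0,b)$. By Lemma 1 and (1), our generator then agrees, modulo earlier generators, with $\Delta_{(a,b)}(L^{(a)}\boxtimes G)$ for a skyscraper sheaf $G$. ∎

## 3. The blocks

Call $\lambda$ *inner* if $p,q\le3s$ and $\lambda\ne(s,s)$. Call it *outer* if $p<3s<q$ or $q<3s<p$. We give definitions for outer weights of the first kind; for the second kind we always take mirrors.

If $p<3s<q$, then $c>0$. Put $\epsilon=q-3s$. Taking $e_0=b-a$ in (3) defines $\mathcal R_\lambda\simeq D(C_{2s-a}\times C_b)$ by
$$D(C_\lambda)=\langle\mathcal R_\lambda,\ (\mathcal J_e)_{b-a\le e<\epsilon}\rangle.\tag{6}$$
Also put $\mathcal R_{(s,s)}=D(C_s\times C_s)$. We call the categories $\Delta_\lambda(\mathcal R_\lambda)$ *residual blocks*.

Let $\mathcal F$ be the collection consisting of:

* the *inner blocks* $\Delta_\lambda(D(C_\lambda))$, for inner $\lambda$;
* the *Jacobian blocks* $\Delta_\lambda(\mathcal J_e)$, for outer $\lambda$ and $p<v\le3s$, equivalently $b-a\le e<-\epsilon$.

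Define $\mathcal F'$ in the same way using $p\le v<3s$, equivalently $b-a<e\le-\epsilon$. Now define six collections.

| Collection | Blocks |
|---|---|
| $\mathcal G_0$ | $\mathcal F$ |
| $\mathcal G_1$ | $\mathcal F$ and the residual blocks with $a+b<2s$ |
| $\mathcal G_2,\ \mathcal G_3$ | $\mathcal F$ and all residual blocks |
| $\mathcal G_4$ | $\mathcal F$ and the residual blocks with $a+b\le2s$ |
| $\mathcal G_5$ | the duals of the blocks of $\mathcal F'$ |

Order blocks by any total order refining the order on $\lambda$. For fixed $\lambda$, put the residual block first and then let $e$ increase. Dualisation reverses the order in $\mathcal G_5$. We will prove that each $\Delta_\lambda$ is fully faithful on the indicated subcategories and that
$$D(\mathcal M)=\langle\mathcal G_0,\ \mathcal G_1\mathcal D,\ \dots,\ \mathcal G_5\mathcal D^5\rangle.\tag{7}$$

## 4. Semiorthogonality

Call a perfect complex on $\mathcal B$ *tautological* if it lies in the thick subcategory generated by the images of the $\mathcal E_\lambda$. This class is closed under duals and tensor products, and contains the images of the $\Delta_\lambda$.

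Let $\mathcal B^\delta$ be the stack of split bundles $E=A\oplus F$, with $A$ a line bundle and $\delta=3\deg A-d$. Note that $\delta\ne0$. *Weights* on $\mathcal B^\delta$ refer to the action with weight $2$ on $A$ and $-1$ on $F$. Evaluation bundles of type $\lambda$ and the objects $\Delta_\lambda(G)$ have weights in $[-p,q]$. The weight of $\mathcal D$ is $-\delta$.

We use the standard filtration of local cohomology [Tel; TW, §1; HL]. Let $S$ be a smooth stratum in a smooth stack, with normal bundle $N$. Suppose $S$ parametrises all iterated extensions of bundles $E_1,E_2,\dots$ that are parametrised by a stack $Z$. For a perfect complex $Y$, the local cohomology $R\Gamma_S(Y)$ is built from the complexes
$$R\Gamma\bigl(Z,\ Y\otimes\det N\otimes\operatorname{Sym}^mN\otimes\operatorname{Sym}^l\Omega\bigr),\qquad \Omega=\bigoplus_{i<j}R\mathrm{Hom}(E_i,E_jK),\tag{8}$$
with $m,l\ge0$. Only parts of weight zero for the central torus contribute. For Harder–Narasimhan strata, $N=\bigoplus_{i<j}R\mathrm{Hom}(E_i,E_j)[1]$.

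**Lemma 3.** *Let $Y=X\mathcal D^{-j}$ with $X$ tautological. Consider the conditions:*

* $(+)$ *for every $\delta>0$, all weights of $Y$ on $\mathcal B^\delta$ are $<6s+3\delta$;*
* $(-)$ *for every $\delta<0$, all weights of $Y$ on $\mathcal B^\delta$ are $>-6s-3|\delta|$.*

*Then:*

*(a) If $j>0$, then $R\Gamma(\mathcal B,Y)=0$.*

*(b) If both conditions hold, restriction $R\Gamma(\mathcal B,Y)\to R\Gamma(\mathcal M,Y)$ is an isomorphism.*

*(c) If $j\ge2$ and at least one condition holds, then $R\Gamma(\mathcal M,Y)=0$.*

*Proof.* (a) Choose $n$ distinct points of $C$, and consider the stack of subsheaves $E'\subset E$ of colength one at each of them. Its projections to the stacks of $E$ and of $E'$ are both $(\mathbb P^2)^n$-bundles. On the fibres of the second, $\mathcal D$ is $\mathcal O(1,\dots,1)$, and evaluation bundles at other points are trivial. Hence the pushforward of $\mathcal E_\lambda\mathcal D^{-j}$ to $C^{a+b}$ lies in degrees $\ge n$ over the tuples avoiding the chosen points. These open sets cover $C^{a+b}$ for every $n$, so the pushforward vanishes.

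(b) Suppose the first Harder–Narasimhan factor of a stratum is a line bundle $A$. Then $\delta>0$, the weights of $N$ and $\Omega$ are nonpositive, and $\det N$ has weight $-3(2s+\delta)$. So $(+)$ kills (8). The remaining unstable strata have factors $(F,A)$ of ranks $(2,1)$, and $(-)$ kills (8) for these.

(c) By mirror symmetry assume $(+)$. In view of (a) and the proof of (b), only strata of type $(2,1)$ remain. For such a stratum, the coefficient $Y'$ in (8) extends by the same formula from $Z$ to $\mathcal B^\delta$. The line bundle $\mathcal D^{-j}\det N$ has degree $1-j<0$ on Hecke lines of $F$. The argument of (a), applied to $F$, gives $R\Gamma(\mathcal B^\delta,Y')=0$.

The complement of $Z$ in $\mathcal B^\delta$ is stratified by the destabilising line subbundle $A_1\subset F$, for which $\delta_1=3\deg A_1-d>0$. Apply (8) again, using the weights attached to $A_1$. The two normal determinants together have weight $-3(2s+\delta_1)$, and all symmetric powers have nonpositive weights. So $(+)$ kills these contributions. Hence $R\Gamma(Z,Y')=R\Gamma(\mathcal B^\delta,Y')=0$. ∎

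For line bundles $A,B$ on $C$, we use the following notation here and in §5:
$$V=R\mathrm{Hom}(A,E),\qquad W=R\mathrm{Hom}(E,B),\qquad U=R\mathrm{Hom}(A,B),$$
$$e=d-3\deg A,\qquad f=3\deg B-d.$$
The ranks of $V,W,U$ are $e-3s$, $f-3s$ and $(e+f)/3-s$.

**Lemma 4.** *On $\mathcal B$, the functor $\Delta_\lambda$ is fully faithful, and $R\mathrm{Hom}(\Delta_\lambda(G'),\Delta_\nu(G))=0$ unless $\lambda\le\nu$.*

*Proof.* It suffices to take $G'=(A^{-1})^{(a)}\boxtimes B^{(b)}$ with $e,f\gg0$ and $e-f$ bounded, since these bundles split-generate $D(C_\lambda)$. Put $X=\Delta_\nu(G)$.

By the Künneth formula, $\Delta_\lambda(G')^\vee$ is the Koszul complex with terms
$$\operatorname{Sym}^{a-j}V^\vee\otimes\operatorname{Sym}^{b-j}W^\vee\otimes\Lambda^jU^\vee$$
associated with the composition $V\otimes W\to U$. On $\mathbb P(V)$ put $\bar E=E/A(-1)$. Then $R\mathrm{Hom}(\bar E,B)$ is the fibre of $W\to U(1)$, so (2) gives
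$$R\mathrm{Hom}(\Delta_\lambda(G'),X)=R\Gamma\bigl(\mathbb P(V),\ X(a)\otimes\operatorname{Sym}^bR\mathrm{Hom}(\bar E,B)^\vee\bigr).$$

The stack of pairs $\mathbb P(V)$ is smooth. Stratify it by the degree $n$ of the zero divisor $D$ of the section. A stratum parametrises extensions of a rank two bundle $F$ by $A(D)(-1)$. Its normal bundle is $H^0(D,\mathcal Hom(A(-1),F))$, of rank $2n$ and weight $-3$.

On the split locus, the torsion of $\bar E$ contributes to $R\mathrm{Hom}(\bar E,B)^\vee$ a bundle of rank $n$ and weight $2$, in odd degree. The rest has weight $-1$. So the $b$-th symmetric power has weights at most $-b+3n$. All weights in (8) are therefore at most
$$q(\nu)-2a-b+3n-6n=q(\nu)-q(\lambda)-3n.$$
This proves vanishing if $q(\nu)<q(\lambda)$. The mirror argument proves it if $p(\nu)<p(\lambda)$.

If $\nu=\lambda$, only the stratum $n=0$ and the top weight of $X$ contribute. We are left with cohomology on the stack of bundles $F$, with the factor $\operatorname{Sym}^bR\mathrm{Hom}(F,B)^\vee$. Write this factor as the pushforward of $\mathcal O(b)$ from the stack of nonzero maps $F\to B(1)$, and again stratify by zeros. For the weights attached to the quotient line bundle, the two twists have total weight $a+2b$, the weights of $X$ are $\ge-a-2b$, and $N,\Omega$ have weight $3$. Again only the extreme weight on the open stratum contributes.

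The result is the $\lambda$-weight space of the fibre of $X$ at $A\oplus\mathcal LA^{-1}B^{-1}\oplus B$. By (1) this is $R\mathrm{Hom}(G',G)$, naturally in $G$. By Yoneda, the composite
$$R\mathrm{Hom}(G',G)\to R\mathrm{Hom}(\Delta_\lambda G',\Delta_\lambda G)\cong R\mathrm{Hom}(G',G)$$
is a scalar. It is nonzero because $\Delta_\lambda$ preserves identities and $\Delta_\lambda G'\neq0$. ∎

**Lemma 5.** *For every object in a block of some $\mathcal G_k$, every weight $w$ on $\mathcal B^\delta$ satisfies*
$$-3s-|\delta|\le\operatorname{sgn}(\delta)\,w<3s+|\delta|.\tag{9}$$

*Proof.* This is clear if $p,q\le3s$. The condition is mirror invariant, so consider $\Delta_\lambda(G)$ with $p<3s<q$. Its weights exceed $-3s$ and have the form $w=q-3i$.

We claim that $w$ does not occur if $G$ is right orthogonal to $\mathcal J_e$ for all
$$-\delta\le e\le-\delta+3i.\tag{10}$$
Substitute $E=A\oplus F$ in (1). A summand of weight $q-3i$ contains $a-l$ factors $A$, for some $l\le i$. Integrating over these factors first, it suffices to show that
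$$R\Gamma\bigl(C_{a-l},\ G|_{(C_{a-l}+D)\times\{D'\}}\otimes A^{(a-l)}\bigr)=0$$
for all $D\in C_l$ and $D'\in C_b$. The subscheme $C_{a-l}+D\subset C_a$ is cut out by a regular section of an iterated extension of the line bundles $\mathcal O(x)^{(a)}$, $x\in D$. Its Koszul resolution is built from the bundles $\mathcal O(-D'')^{(a)}$ with $0\le D''\le D$. This proves the claim.

Now suppose $w\ge3s+|\delta|$, that is, $3i\le\epsilon-|\delta|$. Then the interval (10) lies in $[-\epsilon,\epsilon]$. It contains $\epsilon$ only if $\delta<0$ and $w=3s+|\delta|$. It contains $-\epsilon$ only if $\delta>0$ and $w=3s+\delta$.

For the blocks of $\mathcal G_0,\dots,\mathcal G_4$, (6) gives orthogonality for $-\epsilon\le e<\epsilon$, and (9) follows. For those of $\mathcal F'$, (3) gives orthogonality for $-\epsilon<e\le\epsilon$, and (9) follows for their duals. ∎

**Proposition 6.** *The functors defining the blocks are fully faithful on $\mathcal M$, and the sequence (7) is semiorthogonal.*

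*Proof.* Let $X_1,X_2$ be objects of blocks of $\mathcal G_{k+j}$ and $\mathcal G_k$ respectively. Put $Y=X_1^\vee X_2\mathcal D^{-j}$.

For $j=0,1$, (9) implies both $(+)$ and $(-)$. Lemmas 3 and 4, together with (3), settle these cases and prove full faithfulness.

Let $j=2$. The weights of $X_1$ are either all $\ge-3s$ or all $\le3s$. Together with (9) for $X_2$, this gives $(+)$ or $(-)$ respectively, so Lemma 3(c) applies. Serre duality exchanges $j$ with $6-j$ and $X_1$ with $X_2$, so it settles $j=4,5$.

For $j=3$ we use the following criterion:
$$\begin{gathered}X_i\in\mathcal T(p_i,q_i),\quad \min(p_1+q_2,\ q_1+p_2)<6s\\ \Longrightarrow\quad R\mathrm{Hom}(X_1\mathcal D^j,X_2)=0\quad\text{for }j=2,3,4.\end{gathered}\tag{11}$$
It suffices to check this on evaluation bundles, where it follows from Lemma 3(c) and Serre duality. There are three cases.

* One block is inner. Then (11) applies directly.
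* Both blocks are residual. Then $k=1$, and the table in §3 gives $p_1+q_1+p_2+q_2<12s$. So (11) applies.
* One block is Jacobian, say that of $X_1$; the criterion is symmetric. After mirroring, we may assume $p_1<3s$. If $q_2\le3s$, apply (11). Otherwise $p_2<3s$. Lemma 2 and (5) give a second presentation $X_1\in\mathcal T(\infty,3s)\mathcal D^{\pm1}$, with the minus sign for dual blocks. Apply (11) to this presentation, with $j=4$ or $j=2$. ∎

## 5. A relation between four consecutive twists

By Lemma 1, modulo $\mathcal T_{<\lambda}$ the category $\Delta_\lambda(\mathcal J_e)$ has the same span as either of the following families, where $Y$ runs over evaluation bundles of type $(0,b)$:
$$\operatorname{Sym}^aR\Gamma(EL)\otimes Y,\qquad e(L)=e;\tag{U}$$
$$\Lambda^aR\Gamma(EKL)\otimes Y,\qquad e(L)=e+3c.\tag{D}$$
If $-3c<e<0$, then (4), (5) and their mirrors give
$$(\mathrm U)\subset\mathcal X(p,v)\subset\mathcal P(v)\mathcal D,\qquad (\mathrm D)\subset\mathcal X^*(u,p)\mathcal D^{-1}\subset\mathcal P(u)\mathcal D^{-1}.\tag{12}$$
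Let $\mathcal H_\lambda$ be the span of $\mathcal T_{<\lambda}$ and the $\Delta_\lambda(\mathcal J_e)$ with $-3c<e<0$. The next result controls the rest of $\mathcal T_{\le\lambda}$.

**Proposition 7.** *Put $m=3s+b-a-1$. For either choice of sign,*
$$\mathcal T_{\le\lambda}\subset\bigl[\mathcal H_\lambda,\ \mathcal P(m)\mathcal D^{\pm1},\ \mathcal P(m)\mathcal D^{\pm2},\ \mathcal T(6s-q,6s-p)\mathcal D^{\pm3}\bigr].$$

### 5.1. Resolving a boundary divisor

Let $\rho:\mathcal Q(A,B)\to\mathcal M$ parametrise nonzero maps $\sigma:A\to E$ and $\tau:E\to B$, each up to scalar, with $\tau\sigma=0$. This is Drinfeld's compactification of a space of flags [BG]. By stability it is empty unless $e,f>0$.

We have $\mathcal Q=\mathbb P(R\mathrm{Hom}(\bar E,B))$ over $\mathbb P(V)$. So $\mathcal Q$ is locally a zero locus in a smooth stack, of expected dimension $3s-2+2(e+f)/3$. Fix the zero divisors of $\sigma$ and $\tau$, of total degree $n$. The resulting locus is open in a stack of iterated extensions of three line bundles. By Riemann–Roch it is empty or has dimension $3s-2+2(e+f)/3-2n$.

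Hence $\mathcal Q$ is a local complete intersection of the expected dimension. The locus with $n$ zeros has codimension $n$, and at its generic points all $n$ zeros are distinct.

Let $\mathcal Q_{i,j}\to C^i\times C^j$ be the family with fibres $\mathcal Q(A(\sum x_l),B(-\sum y_l))$. The same count shows that it is Cohen–Macaulay and flat over $C^i\times C^j$. It is finite over $\mathcal Q$, of dimension $\dim\mathcal Q-i-j$.

Let $\mathcal C^{i,j}$ be the $\mathfrak S_i\times\mathfrak S_j$-anti-invariant part of the pushforward of its structure sheaf to $\mathcal Q$. Alternating sums of pullbacks along the maps forgetting a point make this a double complex. Write $\mathcal C^\bullet$ for the total complex.

**Lemma 8.** *The complex $\mathcal C^\bullet$ is a resolution of the line bundle*
$$\mathcal I=\mathcal D^{-1}\otimes\mathcal O\Bigl(\frac{f-2e}3,\frac{e-2f}3\Bigr).$$

*Proof.* Where there are no zeros, $E$ has a filtration with quotients
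$$A(-1,0),\qquad \mathcal LA^{-1}B^{-1}(1,-1),\qquad B(0,1).$$
Taking determinants of cohomology trivialises $\mathcal I$ there.

Consider next a point where all zeros are distinct. Near a zero $z$ of $\sigma$, this map is a section of a twist of the rank two bundle $\ker\tau$. Étale locally, its zero scheme maps isomorphically onto a divisor $h_z=0$ in $\mathcal Q$. The same holds for zeros of $\tau$. The $h_z$ form a regular sequence, by the dimension count. Thus locally
$$\mathcal C^\bullet=\bigotimes_z[\mathcal O\to\mathcal O/(h_z)],$$
which resolves the ideal $(\prod_z h_z)$.

At a point with exactly one zero, the filtration of $E$ persists, with one quotient multiplied by the ideal of the zero scheme. So the trivialisation of $\mathcal I$ extends to an isomorphism $\mathcal I\cong(h_z)$. Since $\mathcal Q$ is Cohen–Macaulay, we obtain a global map $\mathcal I\to\mathcal C^0$. Its composite to $\mathcal C^1$ vanishes, because it does so at the associated points of $\mathcal C^1$. The augmented complex is exact wherever the zeros are distinct.

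Near a point with $n=n_\sigma+n_\tau>0$ zeros, the augmented complex is
$$0\to\mathcal I\to\mathcal C^0\to\dots\to\mathcal C^n\to0.$$
Its last map is surjective. Indeed, let $R_\sigma,R_\tau$ be the finite $\mathcal O_{\mathcal Q}$-algebras of the two zero schemes. Then $\mathcal C^{i,j}$ is a quotient of the ordinary module $\Lambda^iR_\sigma\otimes\Lambda^jR_\tau$, with differentials induced by $1\wedge-$. Say $n_\sigma>0$. By Nakayama's lemma, $R_\sigma$ has $n_\sigma$ module generators, one of which is $1$. Hence $1\wedge-$ maps onto $\Lambda^{n_\sigma}R_\sigma$.

If there is any other cohomology, localise at a generic point of its support. Let $r$ be the codimension of this point and $n$ its number of zeros. The zeros are not distinct, so $r\ge n+1$. The depth of $\mathcal I$ is $r$, and each nonzero $\mathcal C^i$ has depth $r-i$. The Peskine–Szpiro acyclicity lemma [PS] says that a bounded complex $\dots\to L_1\to L_0$, with $\operatorname{depth}L_i\ge i$ and homology of finite length, is exact in positive degrees. It applies here and gives a contradiction. ∎

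### 5.2. Proof of Proposition 7

Mirroring and dualising exchanges the signs and the families (U) and (D). So it suffices to treat the upper sign. Let $\mathcal Z$ be the dual of the span on the right-hand side. Put $\Psi(G)=\Sigma_\lambda(G^\vee)^\vee$. This is a Fourier–Mukai functor, and we must show that its image lies in $\mathcal Z$.

In Steps 1–3, take $e,f\gg0$ with $2/3\le e/f\le3/2$.

**Step 1: two pushforwards.** When $H^1(A^{-1}B)=0$, the stack $\mathcal Q$ has a Koszul resolution on $\mathbb P(V)\times_{\mathcal M}\mathbb P(W)$. Its terms are $\Lambda^iU^\vee(-i,-i)$ for $0\le i\le h=\dim U$.

First replace $A$ by any line bundle with invariant $0<e'\le e$. Then $W$ is a vector bundle of rank greater than $h$. By (2), $\rho_*\mathcal O_{\mathcal Q}(a,b)$ is built from copies of
$$\operatorname{Sym}^{a-i}V^\vee\otimes\operatorname{Sym}^{b-i}W^\vee,\qquad \operatorname{Sym}^{3s-e'-a+i}V\otimes\operatorname{Sym}^{b-i}W^\vee\otimes\mathcal D^{-1}.$$
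Those of the first kind with $i>0$ lie in $\mathcal T_{<\lambda}^\vee$. Those of the second kind lie in $\mathcal P(m)\mathcal D^{-1}$. Therefore the natural map
$$\operatorname{Sym}^aV^\vee\otimes\operatorname{Sym}^bW^\vee\to\rho_*\mathcal O_{\mathcal Q}(a,b)\quad\text{has cone in }\mathcal Z.\tag{13}$$

Next keep $A$, and replace $B$ by any line bundle with invariant $0<f'\le f$. The Koszul term of index $h-i$ for $\mathcal I(a,b)$ is a sum of copies of
$$\mathcal D^{-1}\otimes\mathcal O(a+s-e+i,\ b+s-f'+i).$$
The first coordinate is at most $a+(f'-2e)/3<0$. By (2), $\rho_*\mathcal I(a,b)$ is built from copies of
$$\operatorname{Sym}^{2s-a-i}V\otimes\operatorname{Sym}^{b+s-f'+i}W^\vee\otimes\mathcal D^{-2},$$
$$\operatorname{Sym}^{2s-a-i}V\otimes\operatorname{Sym}^{2s-b-i}W\otimes\mathcal D^{-3}.$$
Their duals lie in $\mathcal P(m)\mathcal D^2$ and $\mathcal T(6s-q,6s-p)\mathcal D^3$ respectively. Hence
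$$\rho_*\mathcal I(a,b)\in\mathcal Z.\tag{14}$$

**Step 2: removing the zeros of $\tau$.** The row $\mathcal C^{\bullet,j}$ is a summand of the pushforward along $C^j$ of the family of rows $\mathcal C^{\bullet,0}$ for the pairs $(A,B(-\sum y_l))$. So Lemma 8, (14) and induction on $f'\le f$ give
$$\rho_*\bigl(\mathcal C^{\bullet,0}(a,b)\bigr)\in\mathcal Z.\tag{15}$$

**Step 3: the leading term.** Put $n=\lfloor e/3\rfloor$. By stability, $\sigma$ has at most $n$ zeros. For $I\subset\{1,\dots,n\}$, let $\mathcal Q_I$ be $\mathcal Q_{|I|,0}$ with points labelled by $I$. Their structure sheaves form a cube, and $\mathcal C^{\bullet,0}$ is the $\mathfrak S_n$-invariant part of its total complex.

In families, (13) gives maps
$$R\Gamma\Bigl(C^I,\operatorname{Sym}^aR\mathrm{Hom}\bigl(A(\textstyle\sum_{l\in I}x_l),E\bigr)^\vee\Bigr)\otimes\operatorname{Sym}^bW^\vee\to\rho_*\mathcal O_{\mathcal Q_I}(a,b)$$
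with cones in $\mathcal Z$. They form an equivariant map of cubes, because they are induced by the universal maps $\sigma,\tau$, which are compatible with forgetting points.

Let $\Xi\subset C\times C_a$ be the universal divisor. Define objects on $C_a$ by
$$\mathcal V=R\Gamma(C,\mathcal O(\Xi)),\qquad T=\operatorname{Cone}(\mathcal O\to\mathcal V),\qquad R_n=\operatorname{Sym}^n(T[-1]).$$
By the Künneth formula, the source above is $\Psi\bigl((\mathcal V^{\otimes I}\otimes A^{(a)})\boxtimes(B^{-1})^{(b)}\bigr)$. The edges of this cube are induced by $\mathcal O\to\mathcal V$. Taking invariant total complexes and using (15), we obtain
$$(R_n\otimes A^{(a)})\boxtimes(B^{-1})^{(b)}\in\mathcal Y:=\Psi^{-1}(\mathcal Z).\tag{16}$$

**Step 4: generation on $C_\lambda$.** The category $\mathcal Y$ equals its span and contains $\mathcal J_{e'}^\vee$ for $-3c<e'<0$. Now allow any $e,f>0$, keeping $n=\lfloor e/3\rfloor$.

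The complex $T$ is the relative tangent complex of the Abel–Jacobi map. It has rank $c-1$ and determinant $\omega_{C_a}^{-1}$. The space $\eta:\mathbb P(T^\vee[-1])\to C_a$ parametrises lines in $H^0(K(-D))$. By (2) there is a triangle
$$R_n\to\eta_*\mathcal O(n)\to\operatorname{Sym}^{c-1-n}(T^\vee[-1])\otimes\omega_{C_a}^{-1}.$$
For a point $y\in C$, the complex $\mathcal V$ is $\mathcal O(y)^{(a)}$ tensored with a pullback from $\operatorname{Pic}^a(C)$. After tensoring with $A^{(a)}\boxtimes(B^{-1})^{(b)}$, the third term therefore lies in the span of the categories $\mathcal J^\vee_{e-3c+3i}$ with $0\le i\le c-1-n$. All these indices lie in $(-3c,0)$. So (16) is equivalent to
$$G_{A,B}:=(\eta_*\mathcal O(n)\otimes A^{(a)})\boxtimes(B^{-1})^{(b)}\in\mathcal Y.$$

Evaluation at $y$ gives a section of $\mathcal O(1)\otimes\eta^*\mathcal O(-y)^{(a)}$. For $2s+1$ distinct points $y$, these sections have no common zero. Their Koszul complex puts $G_{A,B}$ in the span of the $G_{A(-D),B}$ with $0<\deg D\le2s+1$.

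Likewise, $b+1$ distinct divisors $y+C_{b-1}$ have empty intersection. So $G_{A,B}$ lies in the span of the $G_{A,B(D)}$ with $0<\deg D\le b+1$.

The region of pairs $(e,f)$ allowed in Steps 1–3 contains arbitrarily large squares arbitrarily far from both axes. Descending induction therefore proves (16) for all $e,f>0$.

Finally, $R_n$ has a filtration with quotients $\Lambda^i\mathcal V$, for $0\le i\le n$. In (16), the $i$-th quotient contributes an object of $\mathcal J_{e-3i}^\vee$. As $A$ and $B$ vary with $e$ fixed, the terms with $i=0$ span $\mathcal J_e^\vee$. Induction on $n$ gives $\mathcal J_e^\vee\subset\mathcal Y$ for every $e>0$. These categories span $D(C_\lambda)$, since $\mathcal O(y)^{(a)}$ is ample. ∎

## 6. Generation

Let $\mathcal G$ be the category generated by the sequence (7). It is admissible by Proposition 6, so it equals its span. For $0\le k\le5$, it contains the twist by $\mathcal D^k$ of every evaluation bundle of inner type.

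**Proposition 9.** *We have $\mathcal P(n)\mathcal D^k\subset\mathcal G$ in each of the following cases:*

* *$k=2$ or $3$, and $n$ is arbitrary;*
* *$k=1$ and $n\le3s$;*
* *$k=4$ and $n<3s$.*

*Proof.* Induct on $n$, noting that $\mathcal P(n)=0$ for $n<0$. For fixed $n<3s$, treat $k$ in the order $4,3,2,1$. For fixed $n\ge3s$, use the order $1,2,3$. For fixed $n$ and $k$, induct on the weights $\lambda$ with $\min(p,q)=n$.

By mirror symmetry, assume $n=p\le q$. We know that $\mathcal T_{<\lambda}\mathcal D^k\subset\mathcal G$, and must prove the same for $\mathcal T_{\le\lambda}$. We may assume $\lambda$ is not inner, so $q\ge3s$.

**Step 1: $\mathcal H_\lambda\mathcal D^k\subset\mathcal G$.** Fix $-3c<e<0$. It suffices to put one of the families (U), (D), twisted by $\mathcal D^k$, in $\mathcal G$. Recall that $u+v=3s+p$, and choose as follows.

* Suppose $n<3s$. If $p<v\le3s$, we already have a block. If $v\le p$, use (U). Otherwise $u<p$; use (D).
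* Suppose $n\ge3s$ and $k=3$. If $v<3s$, use (U). Otherwise $u\le p$; use (D).
* Suppose $n\ge3s$ and $k=2$. If $u\le3s$, use (D). Otherwise $v<p$; use (U).
* Suppose $n=3s$ and $k=1$. Then $u+v=6s$ and $u\equiv e\not\equiv0\pmod3$. Use (D) if $u<3s$, and (U) if $v<3s$.

By (12), the induction hypothesis applies except in two situations.

The first is (D) with $k=1$, where $u<p\le3s$. We need $\mathcal X^*(u,p)\subset\mathcal G$. By Lemma 2, this category is spanned by mirrors of pieces $\Delta_{\lambda'}(\mathcal J_{e'})$ with $p'\le u$ and $v'\le p$. If $p'<v'$, such a piece lies in an inner or Jacobian block of $\mathcal G_0$. Otherwise it lies in $\mathcal P(v')\mathcal D$ with $v'\le p'<n$, and induction applies.

The second is (U) with $k=4$, where $v\le p<3s$. By (5),
$$\mathcal X(p,v)\mathcal D^4=\mathcal X(v,p)^\vee\mathcal D^5.$$
By Lemma 2, this is spanned by pieces $\Delta_{\lambda'}(\mathcal J_{e'})^\vee\mathcal D^5$ with $p'\le v$ and $v'\le p$. If $p'\le v'$, such a piece lies in a block of $\mathcal G_5\mathcal D^5$. Otherwise it lies in $\mathcal P(v')\mathcal D^4$ with $v'<n$, and induction applies.

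**Step 2: the remaining part.** Suppose $\mathcal G_k$ includes the residual block of $\lambda$. For $\lambda=(s,s)$ we are done. For outer $\lambda$, use the Serre functor to move the components of (6) with $e>0$ to the front. This shows that $\mathcal R_\lambda$ and the $\mathcal J_e$ with $-3c<e<0$ generate $D(C_\lambda)$. Step 1 then finishes the argument.

Otherwise apply Proposition 7, with the upper sign if $k\le2$ and the lower sign if $k\ge3$. Since
$$m=3s+p-q-1<\min(n,3s),$$
its two middle terms lie in $\mathcal G$ by induction. It remains to treat $\mathcal T(6s-q,6s-p)\mathcal D^{k\pm3}$.

* If $n<3s$, then either $k=1$ and $p+q\ge6s$, or $k=4$ and $p+q>6s$. The term lies in $\mathcal P(n)\mathcal D^4$ or in $\mathcal P(n-1)\mathcal D$ respectively. Both have already been treated.
* If $n\ge3s$ and $\lambda\ne(s,s)$, the term involves only inner types.
* If $\lambda=(s,s)$, then $k=1$. The term is spanned by the inner blocks and the block $(s,s)$ of $\mathcal G_4\mathcal D^4$. ∎

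In particular, $\mathcal T(\infty,\infty)\mathcal D^2\subset\mathcal G$. The category $\mathcal T(\infty,\infty)$ is closed under tensor products, summands and duals. For $\deg L\gg0$ it contains the vector bundle $R\Gamma(EL)$, hence its determinant $\mathcal D^{-1}$, and hence every power of $\mathcal D$. These powers span $D(\mathcal M)$, because they realise all three central characters and $\Theta$ is ample. Thus $\mathcal G=D(\mathcal M)$, which proves (7).

## 7. Counting the components

Assign type $(b,a)$ to the dual of a block of type $(a,b)$. A block of type $(a,b)$ in $\mathcal G_k\mathcal D^k$ has central character $a-b-kd$. So each type contributes to $D(M)$ for exactly two values of $k$, differing by three. The inner weights and $(s,s)$ give (A).

**Residual blocks.** An outer weight contributes once if its pair of twists is $\{0,3\}$ or $\{2,5\}$. For the pair $\{1,4\}$ it contributes $2$, $1$ or $0$ times, according as $a+b$ is less than, equal to, or greater than $2s$.

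On weights with $p<3s<q$ and $a\le2s$, consider the involution
$$(a,b)\mapsto(2s-b,\,2s-a).\tag{17}$$
It preserves $a-b$ and the variety $C_{2s-a}\times C_b$, and reverses the sign of $a+b-2s$. So the total is one copy for each such weight. Mirrors give the second copy in (B).

**Jacobian blocks.** For $p<3s<q$, the blocks in $\mathcal F$ correspond to the integers $v\in(p,3s]$ with $v\equiv-d-p\pmod3$. Those of the mirror weight correspond to $v\equiv d-p$. Together there are $\lfloor(2y+1)/3\rfloor$ of them, where $y=3s-p$.

The substitution $v\mapsto3s+p-v$ shows that $\mathcal G_5$ has as many Jacobian blocks of each type as $\mathcal F$. Each type occurs for two twists, which gives the number in (B). This proves the Theorem. ∎

**Comparison with [BM].** For $d=1$, the normalised Poincaré bundle is $E\otimes\mathcal D$. The four components of [BM], twisted by $\Theta$, are our blocks of type $(0,0)$ for $k=0,3$ and of type $(1,0)$ for $k=1,4$. After mutation, the other blocks decompose their complement.

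**Comparison with [GL].** The Gómez–Lee list has two copies of $D(C_a\times C_b)$ for each $a+b<2s$, and one for each $a+b=2s$. Removing (A) leaves only outer weights. Split their components by (3). The residual components then agree with ours, by the involution (17).

For the components $D(J\times C_b)$, put $t=s-b$. Equality of the multiplicities is the identity
$$\sum_{t/2<c<2t}\Bigl\lfloor\frac{4t-2c+1}{3}\Bigr\rfloor=t+2\sum_{t/2<c<t}c.$$
Both sides equal $3r^2-r$ for $t=2r$, and $3r^2+3r+1$ for $t=2r+1$. Thus the two lists have the same refinement.
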